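\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\wt}{\widetilde}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\RD}{RD}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\dist}{dist}
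\DeclareMathOperator{\sgn}{sgn}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Linear lower bounds for Hilbert's 13th Problem\\ at bounded depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a formula for the roots of the general polynomial of degree $n$, built from arithmetic operations, radicals and algebraic functions of $d$ variables. We prove that if the latter are nested at most $r$ deep, then $d\ge (n-4)/(2^{r+1}-2)-3$. Thus at every fixed depth the number of variables needed grows linearly with $n$. As one application, the general polynomial cannot be reduced by radicals to fewer than $n/2-5$ parameters, which answers a question of Chernousov--Gille--Reichstein. We also prove the lower bound in Hilbert's Sextic Conjecture when the accessory irrationalities are unnested radicals. The proofs use wild ramification at the prime $2$ and the homology of chessboard complexes.
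\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{resolvent degree} $\RD(n)$, defined by Brauer \cite{Br} and Arnol'd--Shimura \cite{AS}, is the least $d$ for which the roots of
\[
P(z)=z^n+a_1z^{n-1}+\cdots+a_n
\]
can be written in terms of the $a_i$ using algebraic functions of at most $d$ variables. Computing it is the algebraic form of Hilbert's 13th Problem \cite{Hi1,Hi2}. Farb and Wolfson \cite{FW1} developed the general theory and conjectured that $\RD(n)\to\infty$. The best upper bound, due to Reichstein--Scavia \cite{RS}, is $\RD(n)\le n-2-\lfloor\sqrt{n-2}\rfloor$ for $n\ge5$. It is not known whether $\RD(n)>1$ for any $n$.

In this paper we prove a lower bound, linear in $n$, for all formulas in which the nesting of functions is bounded. There is no restriction on the number of functions, on their degrees, or on the use of radicals and division. We do not settle the problem for unbounded nesting, and so we do not prove that $\RD(n)>1$.

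\subsection{The depth of a formula}

Let $K=\C(a_1,\dots,a_n)$, and let $E=\C(x_1,\dots,x_n)$ be the splitting field of $P$. A finite extension $L'/L$ of fields over $\C$ has \emph{essential dimension} $\ed(L'/L)\le d$ if $L'=L\otimes_FF'$ for some subfield $\C\subset F\subset L$ with $\trdeg_\C F\le d$ and some finite extension $F'/F$. Passing from $L$ to $L'$ amounts to evaluating one algebraic function of $d$ variables at elements of $L$.

\begin{definition}[{\bf Resolvent degree at depth \boldmath$r$}]\label{def:depth}
A \emph{layer in $d$ variables} over $L$ is a compositum of finitely many extensions of $L$, each of essential dimension at most $d$. A \emph{formula of depth $r$ in $d$ variables} for $E/K$ is a tower of finite extensions
\begin{equation}\label{eq:tower}
K=K_0\subset K_0'\subset K_1\subset K_1'\subset\cdots\subset K_r\subset K_r',\qquad E\subset K_r',
\end{equation}
in which each $K_i/K_{i-1}'$ is a layer in $d$ variables and each $K_i'/K_i$ is solvable by radicals. Let $\RD^{(r)}(n)$ be the least $d$ for which such a formula exists. The same definition applies to any finite extension, and so to any branched cover of complex varieties.
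\end{definition}

Every formula has some depth, so for $n\ge5$ the non-increasing sequence $\RD^{(1)}(n),\RD^{(2)}(n),\dots$ is eventually equal to $\RD(n)$.

\begin{examples}\mbox{}
\begin{enumerate}
\item The Bring--Hamilton reduction \cite{Ham} gives $\RD^{(1)}(n)\le n-4$ for $n\ge5$.
\item Hilbert's solution of the equation of degree $9$ \cite{Hi2} has depth two. The first layer finds a line on a cubic surface.
\item The basic step in \cite{RS} removes $\ell$ terms from $P$ by a Tschirnhaus transformation that depends only on $a_1,\dots,a_{\ell^2}$. This gives $\RD^{(2)}(n)\le n-\sqrt n+O(1)$.
\end{enumerate}
\end{examples}

Our main result is the following.

\begin{theorem}[{\bf Linear growth at bounded depth}]\label{thm:main}
For all $n\ge5$ and $r\ge1$,
\[
\RD^{(r)}(n)\ \ge\ \frac{n-4}{2^{r+1}-2}-3 .
\]
\end{theorem}

For each fixed $r$ this determines $\RD^{(r)}(n)$ up to a constant factor. For example, $n/6-4\le\RD^{(2)}(n)\le n-\sqrt n+O(1)$. The theorem also says that any formula in $d$ variables has depth greater than $\log_2\bigl(n/(2d+6)\bigr)$. So a bound $\RD(n)=o(n)$ could only come from formulas of unbounded depth.

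\subsection{Auxiliary equations of lower degree}

In the classical reductions, equations of lower degree are regarded as already solved. Theorem~\ref{thm:main} is the case $m=5$ of a result that allows this. Recall that a \emph{section} of a group is a quotient of a subgroup.

\begin{theorem}[{\bf Formulas with auxiliary equations}]\label{thm:general}
Let $m\ge5$. Consider a tower \eqref{eq:tower} in which $K_i/K_{i-1}'$ is a layer in $d_i$ variables, and in which the Galois group of the Galois closure of each $K_i'/K_i$ has no section isomorphic to $A_m$. Then
\[
n\ <\ 2^rm+\sum_{i=1}^r2^{r-i}(2d_i+1).
\]
\end{theorem}

The case $r=1$ gives the following.

\begin{corollary}[{\bf Reduction of parameters}]\label{cor:radicals}
Let $m\ge5$, and let $L$ be obtained from $K$ by successively adjoining radicals and roots of equations of degree less than $m$. Then
\[
\ed(EL/L)\ \ge\ n/2-m .
\]
In particular, $P$ cannot be reduced by radicals to fewer than $n/2-5$ parameters.
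\end{corollary}

Buhler and Reichstein \cite{BuRe} proved that $\ed(E/K)\ge\lfloor n/2\rfloor$. Their bound therefore survives, up to an additive constant, every solvable extension of $K$. Chernousov, Gille and Reichstein \cite[Problem 9.3]{CGR} asked whether every equation can be reduced to one parameter by (i) an abelian or (ii) a solvable extension. Corollary~\ref{cor:radicals} shows that both answers are negative for $n\ge13$.

\subsection{Hilbert's Sextic Conjecture}

For abelian extensions we can find the exact degree at which reduction to one parameter stops. Klein \cite{Kl} reduced the quintic to the icosahedral equation, and for this it is enough to adjoin square roots of elements of $K$. Hilbert \cite{Hi2} conjectured that the sextic needs two parameters, whatever accessory irrationalities are used.

\begin{theorem}[{\bf The sextic with unnested radicals}]\label{thm:sextic}
Let $n\ge6$, and let $L/K$ be a finite Galois extension whose group has abelian Sylow $2$-subgroups. Then $\ed(EL/L)\ge2$.
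\end{theorem}

Here $L$ can be any compositum of radicals of elements of $K$, splitting fields of cubics over $K$, and $A_5$-extensions of $K$. Nested square roots are not covered.

\subsection{The method}

Consider valuations on $E$ with residue characteristic $2$. If two roots $x_a,x_b$ are close for such a valuation, then the transposition $(a\,b)$ lies in its wild inertia group. An accessory irrationality can destroy this ramification. To protect it, we set aside a \emph{reservoir} of other pairs of roots that are exactly as close as $x_a$ and $x_b$. The permutations of these pairs give a general polynomial of about half the degree over the residue field. By induction, the first $r-1$ layers do not solve that polynomial. Taking a commutator then shows that $(a\,b)$, multiplied by a fixed transposition, is still in the inertia group.

Two overlapping transpositions cannot lie in one $2$-group. As the close pairs vary, the pattern of which ones are compatible is a chessboard complex. Its homology forces the last function in the formula to have many variables. The additive way in which these two steps combine is what makes the bound linear.

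\subsection{Historical remarks}

Inertia groups have been used to bound essential dimension since \cite{BuRe} and \cite{RY}. These methods allow accessory irrationalities of degree prime to a given $p$. Accessory irrationalities of bounded degree were treated by Farb--Wolfson \cite{FW2} and Shukla \cite{Sh}. For formulas without division, see Khovanskii \cite{Kh}. None of these results allows both division and arbitrary radicals.

Several of our tools have a history. Reduction to characteristic $p$ was applied to essential dimension in \cite{BRV} and \cite{FKW}. P\'al \cite{Pa} used non-solvable residue extensions to obstruct solvable points on curves. The fields of \S\ref{sec:closure} are truncations of Reichstein's level $d$ closure \cite{Re}, and Lemma~\ref{lem:last} is a variant of the result on accessory irrationalities in \cite[\S2.4]{FW1}. The dimension estimate in \S\ref{sec:criterion} is the easy half of a theorem of Bieri--Groves \cite{BG}. The homology of chessboard and matching complexes, and its relation to Quillen's complex of $2$-subgroups \cite{Qu}, is studied in \cite{Bo} and \cite{BLVZ}.

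\section{Closures of bounded depth}\label{sec:closure}

In this section we collect all formulas of a given shape into one algebraic extension, and we show that this extension behaves well on residue fields. Our induction passes through characteristic $2$, so we work over a general ground field.

\subsection{Definitions}

\begin{convention}\mbox{}
\begin{enumerate}
\item The ground field $k$ is algebraically closed, and all fields contain $k$.
\item For a field $L$ with algebraic closure $\Omega$ we put $\Gamma_L:=\Aut(\Omega/L)$. For a subfield $F\subset L$ we write $\overline F$ for its algebraic closure in $\Omega$.
\item We fix $m\ge5$. A finite group is \emph{small} if it has no section isomorphic to $A_m$. A profinite group is small if its finite quotients are.
\end{enumerate}
\end{convention}

Solvable groups are small, and so is $S_\ell$ for $\ell<m$. Since $A_m$ is simple, small groups are closed under subgroups, quotients and extensions. A profinite group $H$ therefore has a least closed normal subgroup $H^\circ$ with small quotient, and $(H^\circ)^\circ=H^\circ$. A continuous homomorphism $H\to H_1$ maps $H^\circ$ into $H_1^\circ$, and onto $H_1^\circ$ if it is surjective.

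\begin{definition}[{\bf The closure of type \boldmath$\bd$}]
For $d\ge0$, let $L^{[d]}\subset\Omega$ be the compositum of $L$ and the fields $\overline F$, where $k\subset F\subset L$ and $\trdeg_kF\le d$. Let $L\ang d$ be the fixed field of $(\Gamma_{L^{[d]}})^\circ$. For a possibly empty sequence $\bd=(d_1,\dots,d_r)$, put
\[
L_\bd:=L\ang0\ang{d_1}\cdots\ang{d_r}.
\]
\end{definition}

Note that $L^{[0]}=L$, and that each $L\ang d$ is perfect.

\begin{lemma}[{\bf Basic properties}]\label{lem:basic}\mbox{}
\begin{enumerate}
\item $L_\bd/L$ is normal.
\item Let $L\subset L'$, and let $k'$ be algebraically closed with $k\subset k'\subset L'$. Then $L_\bd\subset L'_\bd$, where the second closure is formed over $k'$.
\item Every tower as in Theorem~\ref{thm:general} is contained in $K_\bd$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any $k$-automorphism of $\Omega$ preserving $L$ preserves $L\ang d$, which gives (1). For (2), we have $L^{[d]}\subset L'^{[d]}$ because $\trdeg_{k'}Fk'\le\trdeg_kF$. Restriction maps $(\Gamma_{L'^{[d]}})^\circ$ into $(\Gamma_{L^{[d]}})^\circ$, so $L\ang d\subset L'\ang d$. Now iterate. For (3), a layer in $d$ variables over $L$ lies in $L^{[d]}$, and a Galois extension of $L$ with small group lies in $L\ang0$.
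\end{proof}

The next lemma says that a simple extension which is solved by a layer is solved by a single function in that layer.

\begin{lemma}[{\bf The last layer}]\label{lem:last}
Let $L$ be perfect, and let $L'/L$ be a finite Galois extension with group $G$. Assume one of the following.
\begin{enumerate}
\item $L'\subset L\overline F$ for some $k\subset F\subset L$ with $\trdeg_kF\le d$.
\item $G$ is simple and not small, and $L'\subset L\ang d$.
\end{enumerate}
Then $L'$ has a $G$-stable subfield $F'\supset k$ with $\trdeg_kF'\le d$ on which $G$ acts faithfully.
\end{lemma}

\begin{proof}
In case (1), the extension $\overline F/(L\cap\overline F)$ is Galois, and its group is identified with $\Gal(L\overline F/L)$ by restriction. So $F':=L'\cap\overline F$ satisfies $LF'=L'$, and it has the required properties.

In case (2), the image of $\Gamma_{L^{[d]}}$ in $G$ is normal. If it were $G$, then $(\Gamma_{L^{[d]}})^\circ$ would map onto $G^\circ=G$, contrary to $L'\subset L\ang d$. So $L'\subset L^{[d]}$, and hence $L'\subset L\overline F_1\cdots\overline F_t$ for finitely many $F_i\subset L$ of transcendence degree at most $d$. Each $N_i:=\Gamma_{L\overline F_i}$ is normal in $\Gamma_L$, so its image in $G$ is trivial or $G$. If two normal subgroups map onto $G$, then so does their intersection, since it contains their commutator and $G$ is perfect. As $\bigcap N_i$ has trivial image, so does some $N_i$. We are now in case (1).
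\end{proof}

\subsection{Specialization}

Given a valuation on a field, we write $\wt L$ for the residue field of a subfield $L$. We use the following standard facts; see \cite[Chapters 3 and 5]{EP}. Let $L'/L$ be a normal extension.

\begin{enumerate}
\item[(V1)] Every valuation on $L$ extends to $L'$, and $\Aut(L'/L)$ acts transitively on the extensions.
\item[(V2)] The stabilizer of an extension, called its \emph{decomposition group}, maps onto $\Aut(\wt{L'}/\wt L)$. The kernel, called the \emph{inertia group}, is prosolvable.
\item[(V3)] Restriction to a normal subextension maps decomposition groups onto decomposition groups, and inertia groups onto inertia groups.
\item[(V4)] $\wt\Omega$ is an algebraic closure of $\wt L$, and $\trdeg_{\tilde k}\wt L\le\trdeg_kL$.
\end{enumerate}

\begin{lemma}[{\bf Specialization does not increase depth}]\label{lem:special}
Fix a valuation on $\Omega$. The residue field of $L_\bd$ is contained in $(\wt L)_\bd$, formed over $\tilde k$. Consequently, every automorphism of $\wt\Omega$ over $(\wt L)_\bd$ is induced by an element of $\Gamma_{L_\bd}$ that preserves the valuation.
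\end{lemma}

\begin{proof}
The second statement follows from the first and (V2). For the first, by Lemma~\ref{lem:basic}(2) it is enough to show that the residue field of $L\ang d$ lies in $\Lambda:=\wt L\ang d$.

Let $H$ be the preimage of $\Gamma_\Lambda=\Aut(\wt\Omega/\Lambda)$ in the decomposition group of $\Omega/L$. Then $H$ maps onto $\Gamma_\Lambda$. Since $\Gamma_\Lambda^\circ=\Gamma_\Lambda$, so does $H^\circ$.

Let $k\subset F\subset L$ have transcendence degree at most $d$. By (V4), the residue field of $\overline F$ lies in $\wt L^{[d]}\subset\Lambda$. So $H$ acts on $\overline F$ through the inertia group of $\overline F/F$, which is small by (V2). Hence $H^\circ$ fixes $\overline F$ pointwise. This holds for all such $F$, so $H^\circ\subset\Gamma_{L^{[d]}}$, and therefore $H^\circ=(H^\circ)^\circ$ fixes $L\ang d$. The residue field of $L\ang d$ is thus fixed by $\Gamma_\Lambda$. As $\Lambda$ is perfect, it is contained in $\Lambda$.
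\end{proof}

\section{Wild inertia and transcendence degree}\label{sec:criterion}

In this section we bound from below the transcendence degree of a field with a group action, using the inertia groups of a family of valuations.

\subsection{Valuations of residue characteristic 2}

\begin{convention}\label{conv:valued}
In this section $k$ carries a valuation $v$ with value group $\R$ and with $v(2)>0$. A \emph{valuation} on an extension of $k$ means a real-valued valuation extending $v$. A family of valuations $v_w$ is \emph{continuous} if $w\mapsto v_w(f)$ is continuous for each $f\ne0$.
\end{convention}

Every algebraically closed field of characteristic $0$ or $2$ is contained in such a $k$. Indeed, start with the $2$-adic valuation on $\Q$ or the trivial valuation on $\mathbb F_2$, and extend it to a real valuation on the given field. Then adjoin an indeterminate of each real value and take an algebraic closure.

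Let a finite group $G$ act faithfully by $k$-automorphisms on a field $F$, and let $u$ be a valuation on $F$. Any nonzero element of $F$ can be scaled by $k^\times$ to have value $0$, so the inertia group of $u$ is
\[
I(u)=\{g\in G: u(gf-f)>u(f)\text{ for all }f\in F^\times\}.
\]
\emph{This is a $2$-group.} Indeed, an element $g$ of odd prime order has an eigenvector $f$ whose eigenvalue $\zeta\ne1$ is a root of unity of odd order. Then $v(\zeta-1)=0$, so $g\notin I(u)$.

\para{Monomial valuations} Let $z_1,\dots,z_n$ be a basis for the linear forms in $x_1,\dots,x_n$. The \emph{monomial valuation} on $k(x_1,\dots,x_n)$ giving $z_i$ the weight $\omega_i\in\R$ is defined by
\[
u\Bigl(\sum_\alpha c_\alpha z^\alpha\Bigr)=\min_\alpha\Bigl(v(c_\alpha)+\sum_i\alpha_i\omega_i\Bigr).
\]
It varies continuously with the weights. If $c_i\in k$ has value $\omega_i$, then the residues of the $z_i/c_i$ are algebraically independent over $\tilde k$ and generate the residue field. The following are immediate from this description.

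\begin{enumerate}
\item[(M1)] Two weighted bases define the same valuation if each member of either basis has value at least its weight for the valuation defined by the other.
\item[(M2)] A permutation $g$ of the $x_i$ preserves $u$ if $u(gz_i-z_i)\ge\omega_i$ for all $i$. It lies in $I(u)$ if all these inequalities are strict.
\end{enumerate}

\subsection{The criterion}

For a finite simplicial complex $M$ with vertex set $S$, put
\[
B(M):=\{w\in[0,1]^S:\text{the support of $w$ is empty or a simplex of }M\}.
\]
Let $B_s(M)\subset B(M)$ be the set where $w_s=1$, and let $\partial B(M):=\bigcup_sB_s(M)$. Radial rescaling identifies $\partial B(M)$ with $M$, and $B(M)$ is the cone on it. Hence
\begin{equation}\label{eq:cone}
H^j(B(M),\partial B(M))\cong\wt H^{j-1}(M),
\end{equation}
naturally in $M$. All cohomology will be \v Cech cohomology with coefficients in $\Q$.

For a subset $S$ of a finite group, consisting of involutions, let $N(S)$ be the simplicial complex whose simplices are the nonempty subsets of $S$ that generate a $2$-group.

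\begin{proposition}[{\bf Inertia criterion}]\label{prop:criterion}
Let $E\supset k$ be a field with algebraic closure $\Omega$. Let $k\subset F\subset\Omega$ be a field on which a finite group $G$ acts faithfully over $k$. Let $S\subset G$ be a set of involutions, let $M\subset N(S)$ be a subcomplex with vertex set $S$, and let $(v_w)_{w\in B(M)}$ be a continuous family of valuations on $E$. Suppose that:
\begin{enumerate}
\item if $w\in B_s(M)$ and $\bar v$ is any extension of $v_w$ to $\Omega$, then $s\in I(\bar v|_F)$; and
\item the restriction $\wt H^{j-1}(N(S))\to\wt H^{j-1}(M)$ is nonzero.
\end{enumerate}
Then $\trdeg_kF\ge j$.
\end{proposition}

\begin{proof}
Suppose that $\trdeg_kF<j$. Write $N=N(S)$.

\para{Step 1: the space of extensions} For a normal extension $E'/E$ in $\Omega$, let
\[
X(E'):=\{(w,u): w\in B(M),\ u\text{ is an extension of $v_w$ to }E'\}\subset B(M)\times\R^{E'^\times},
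\]
with the product topology. This subset is closed, since the family $v_w$ is continuous. If $f\in E'^\times$ has minimal polynomial $T^\ell+b_1T^{\ell-1}+\cdots+b_\ell$ over $E$, then $u(f)\ge\min_iv_w(b_i)/i$. This is bounded below on $B(M)$, and the same applies to $1/f$. So $X(E')$ is compact and Hausdorff. By (V1) the projections $X(\Omega)\to X(E')\to B(M)$ are surjective. Let $X_s(E')$ be the preimage of $B_s(M)$.

\para{Step 2: choosing finitely many functions} Let $\sigma\subset S$ be a nonempty set that is not a simplex of $N$. No valuation on $F$ has $\sigma$ in its inertia group. So by (1), given one point of $X_s(\Omega)$ for each $s\in\sigma$, some $f\in F^\times$ does not take the same value at all of them. Since $\prod_{s\in\sigma}X_s(\Omega)$ is compact, finitely many functions $f$ suffice for all such choices. Let $f_1,\dots,f_t\in F^\times$ suffice for all $\sigma$, and let $E'/E$ be a finite normal extension containing them. Put $X:=X(E')$, $X_s:=X_s(E')$ and $\partial X:=\bigcup X_s$. Define
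\[
\psi\colon X\to\R^t,\qquad\psi(w,u):=(u(f_1),\dots,u(f_t)).
\]
Let $Y$, $Y_s$ and $\partial Y$ be the images of $X$, $X_s$ and $\partial X$. These sets are compact, and
\begin{equation}\label{eq:disjoint}
\bigcap_{s\in\sigma}Y_s=\emptyset\qquad\text{for every nonempty }\sigma\notin N.
\end{equation}

\para{Step 3: $Y$ has dimension less than $j$} Any $j$ of the $f_i$ satisfy a nonzero polynomial relation over $k$. For each valuation, two distinct terms of this relation have the same value. So the projection of $Y$ to any $j$ coordinates lies in a finite union of affine hyperplanes. It follows that $Y$ lies in a finite union of affine subspaces, none of which projects onto a $j$-dimensional coordinate space. Each of these has dimension less than $j$. Thus $Y$ has covering dimension less than $j$, and
\begin{equation}\label{eq:vanish}
H^j(Y,\partial Y)=0 .
\end{equation}

\para{Step 4: factoring the projection through $Y$} For small $\epsilon>0$, the $\epsilon$-neighborhoods of the $Y_s$ still satisfy \eqref{eq:disjoint}. So the functions
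\[
\theta_s(y):=\max\{0,\,1-\dist(y,Y_s)/\epsilon\}
\]
define a map $\theta\colon Y\to B(N)$ taking $Y_s$ into $B_s(N)$. Let $\pi\colon X\to B(M)\subset B(N)$ be the projection. Both $\pi$ and $\theta\psi$ take $X_s$ into $B_s(N)$, and hence so does their coordinatewise minimum $\rho$. The support of $\rho(x)$ is contained in those of $\pi(x)$ and $\theta\psi(x)$. Therefore the straight-line homotopies from $\rho$ to $\pi$ and from $\rho$ to $\theta\psi$ stay in $B(N)$, and they keep $X_s$ in $B_s(N)$. So $\pi$ and $\theta\psi$ are homotopic as maps of pairs $(X,\partial X)\to(B(N),\partial B(N))$. By \eqref{eq:vanish}, the composite
\begin{equation}\label{eq:composite}
H^j(B(N),\partial B(N))\longrightarrow H^j(B(M),\partial B(M))\longrightarrow H^j(X,\partial X)
\end{equation}
is zero.

\para{Step 5: transfer} The finite group $\Delta:=\Aut(E'/E)$ acts on $X$, transitively on the fibers over $B(M)$. The map $X/\Delta\to B(M)$ is a continuous bijection from a compact space to a Hausdorff space, hence a homeomorphism. For a finite group $\Delta$ acting on a compact Hausdorff space $Z$, pullback gives an isomorphism $H^*(Z/\Delta)\cong H^*(Z)^\Delta$ \cite[Theorem III.7.2]{Bre}. Applying this to $X$ and $\partial X$, and using the five lemma, we see that the second map in \eqref{eq:composite} is injective. The first map is nonzero by (2) and \eqref{eq:cone}. This is a contradiction.
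\end{proof}

\section{The general polynomial}\label{sec:general}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:general}. Given $\bd=(d_1,\dots,d_r)$, define
\[
n_0:=m,\qquad n_i:=2n_{i-1}+2d_i+1,\qquad\text{so that}\quad n_r=2^rm+\sum_{i=1}^r2^{r-i}(2d_i+1).
\]

\begin{theorem}[{\bf The alternating group survives}]\label{thm:survive}
Let $k$ be algebraically closed of characteristic $0$ or $2$. Let $E=k(x_1,\dots,x_n)$ and $K=E^{S_n}$. If $n\ge n_r$, then the image of $\Gamma_{K_\bd}$ in $\Gal(E/K)=S_n$ is $A_n$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}, assuming Theorem~\ref{thm:survive}]
By Lemma~\ref{lem:basic}(3), a tower as in Theorem~\ref{thm:general} gives $E\subset K_\bd$. So $n<n_r$, which is the assertion of that theorem. For $m=5$ and $d_1=\cdots=d_r=d$, this inequality reads $n\le(2^r-1)(2d+6)+4$, which is Theorem~\ref{thm:main}.
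\end{proof}

We prove Theorem~\ref{thm:survive} by induction on $r$, for all $k$ at once. For $r=0$ the image is $S_n^\circ$, which is $A_n$ because $n\ge m$.

For the rest of this section, let $r\ge1$ and assume the theorem for $\bd':=(d_1,\dots,d_{r-1})$. By Lemma~\ref{lem:basic}, the image in question is a normal subgroup of $S_n$ contained in $A_n$, and it can only shrink when $k$ is enlarged. So it is enough to show that $E\not\subset K_\bd$, and we may assume that $k$ is as in Convention~\ref{conv:valued}. Put
\[
L:=K_{\bd'},\qquad q:=n_{r-1}-1,\qquad j:=d_r+1 .
\]
By induction, $\Gal(EL/L)=A_n$. By hypothesis, $n\ge2q+2j+1$.

\subsection{The chessboard and the reservoir}

Inside $\{1,\dots,n\}$ choose, all disjoint from one another, a set of $j$ \emph{rows}, a set of $j+1$ \emph{columns}, and $q$ ordered pairs $e_1,\dots,e_q$, which form the \emph{reservoir}. A \emph{square} is an ordered pair consisting of a row and a column. For any pair $e=(a,b)$, let $\tau_e$ be the transposition $(a\,b)$. For a square $e$, put
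\[
s_e:=\tau_e\tau_{e_1}\in A_n .
\]
Let $S$ be the set of the $s_e$. We identify $S$ with the set of squares, and we put $M:=N(S)$.

\begin{lemma}[{\bf The chessboard complex}]\label{lem:chess}
The simplices of $M$ are the nonempty sets of pairwise disjoint squares, and $\wt H^{j-1}(M)\ne0$.
\end{lemma}

\begin{proof}
Disjoint squares give commuting involutions. If distinct squares $e,e'$ share a row or a column, then $s_es_{e'}=\tau_e\tau_{e'}$ is a $3$-cycle. This proves the first statement, and shows that $\dim M=j-1$.

Number the rows $1,\dots,j$ and the columns $1,\dots,j+1$, and consider the nonzero chain
\[
\sum_{\pi\in S_{j+1}}\sgn(\pi)\,\bigl[(1,\pi(1)),\dots,(j,\pi(j))\bigr].
\]
The face omitting row $i$ occurs for $\pi$ and for $\pi\circ(i\ \,j{+}1)$, with opposite signs. So this chain is a cycle. It is not a boundary, since it has top dimension.
\end{proof}

We now define a family of valuations on $E$. Let $w\in B(M)$, and choose a simplex $\sigma$ containing its support. Set $w_{e_i}:=1$ for each pair $e_i$ in the reservoir. For each pair $e=(a,b)$ in $\sigma$ or in the reservoir, replace the variable $x_b$ by
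\[
y_e:=x_b-x_a .
\]
Let $v_w$ be the monomial valuation that gives $y_e$ the weight $w_e$ and gives the remaining $x_i$ the weight $0$. If $w_e=0$ then, by (M1), it makes no difference whether we use $x_b$ or $y_e$. So $v_w$ does not depend on $\sigma$, and $(v_w)_{w\in B(M)}$ is a continuous family.

Since $\tau_ex_a-x_a=y_e$ and $\tau_ey_e-y_e=-2y_e$, it follows from (M2) that
\begin{equation}\label{eq:tau}
\tau_e\in I(v_w)\qquad\text{whenever }w_e>0 .
\end{equation}

\subsection{The reservoir protects inertia}

The following lemma is where the induction hypothesis is used a second time, now in characteristic $2$.

\begin{lemma}[{\bf Inertia survives \boldmath$r-1$ layers}]\label{lem:reservoir}
Let $e$ be a square with $w_e=1$, and let $\bar v$ be any extension of $v_w$ to $\Omega$. Then the inertia group of $\bar v$ in $\Gamma_L$ contains an element that acts on $E$ as $s_e$.
\end{lemma}

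\begin{proof}
Put $e_0:=e$, and write $e_i=(\alpha_i,\beta_i)$ for $0\le i\le q$. Let $\Sigma\cong S_{q+1}$ be the subgroup of $S_n$ that permutes these ordered pairs and fixes all other indices. Every $y_{e_i}$ has weight $1$, so $\Sigma$ preserves $v_w$. Put $K':=E^\Sigma$.

\para{The residue extension} Choose $c\in k$ with $v(c)=1$. Let $\xi_i$ and $\eta_i$ be the residues of $x_{\alpha_i}$ and $y_{e_i}/c$. Then $\wt E=\tilde k(\xi,\eta,\zeta)$ is a rational function field in $n$ variables, where $\zeta$ denotes the residues of the other variables, suitably scaled. The group $\Sigma$ permutes the pairs $(\xi_i,\eta_i)$ and fixes $\zeta$. By Lagrange interpolation there are unique $\gamma_0,\dots,\gamma_q\in\wt E$ with
\[
\eta_i=\gamma_0+\gamma_1\xi_i+\cdots+\gamma_q\xi_i^q\qquad(0\le i\le q).
\]
By uniqueness the $\gamma_\ell$ are $\Sigma$-invariant. The $n$ elements $\xi,\gamma,\zeta$ generate $\wt E$, so they are algebraically independent. Let $\kappa$ be the algebraic closure of $\tilde k(\gamma,\zeta)$ in $\wt\Omega$. Then
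\[
\wt{K'}\ \subset\ \wt E^{\,\Sigma}\ \subset\ \Lambda:=\kappa(\xi_0,\dots,\xi_q)^{S_{q+1}} .
\]
Here $\Lambda$ is the coefficient field of the general polynomial of degree $q+1=n_{r-1}$ over $\kappa$, and $\wt\Omega$ is an algebraic closure of $\Lambda$.

\para{Moving $e$ into the reservoir} By the induction hypothesis over $\kappa$, some automorphism of $\wt\Omega$ fixes $\Lambda_{\bd'}$ and takes $\xi_0$ to $\xi_1$. By Lemma~\ref{lem:basic}(2) it fixes $(\wt{K'})_{\bd'}$. By Lemma~\ref{lem:special}, it is induced by some $h\in\Gamma_{K'_{\bd'}}$ that preserves $\bar v$. Since $h$ fixes $K'$, it acts on $E$ by an element of $\Sigma$, and this element takes $e$ to $e_1$. Since $L=K_{\bd'}\subset K'_{\bd'}$, we also have $h\in\Gamma_L$.

\para{The commutator} By \eqref{eq:tau} and (V3), the inertia group of $\bar v$ in $\Gamma_K$ contains an element $g$ that acts on $E$ as $\tau_e$. Consider $ghg^{-1}h^{-1}$. It lies in the inertia group, which is normal in the decomposition group. It lies in $\Gamma_L$, which is normal in $\Gamma_K$. It acts on $E$ as $\tau_e\tau_{e_1}=s_e$.
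\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:survive}]
Suppose that $E\subset K_\bd=L\ang{d_r}$. By Lemma~\ref{lem:last}(2), there is an $A_n$-stable subfield $F\subset EL$ on which $A_n=\Gal(EL/L)$ acts faithfully, with $\trdeg_kF\le d_r$. Apply Proposition~\ref{prop:criterion} to $F$, $S$, $M$ and the family $(v_w)$. Hypothesis (1) holds by Lemma~\ref{lem:reservoir}, and hypothesis (2) holds by Lemma~\ref{lem:chess}. We conclude that $\trdeg_kF\ge j=d_r+1$, a contradiction.
\end{proof}

\section{The sextic}\label{sec:sextic}

In this section we prove Theorem~\ref{thm:sextic}. Six roots leave no room for a reservoir. Instead we protect inertia using commutators in a dihedral group of order $8$, and we replace the chessboard complex by an octagon.

Extending constants replaces $\Gal(L/K)$ by a subgroup and does not increase $\ed(EL/L)$. So we may replace $\C$ by a field $k$ as in Convention~\ref{conv:valued}. Fix $0<\epsilon<v(2)$.

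\subsection{A square of valuations}

For $(\lambda,\mu)\in[0,\epsilon]^2$, let $v_{\lambda,\mu}$ be the monomial valuation on $E$ with weights
\[
\begin{array}{c|c|c|c|c|c}
x_1&x_5&x_1-x_3&x_5-x_6&x_1-x_2&x_1-x_2-x_3+x_4\\ \hline
0&0&\mu&\lambda&\lambda+\mu&\lambda+2\mu
\end{array}
\]
and with weight $0$ for $x_7,\dots,x_n$.

\begin{lemma}[{\bf Symmetries of the square}]\label{lem:square}\mbox{}
\begin{enumerate}
\item The permutations $g=(12)(56)$ and $g'=(13)(24)$ preserve $v_{\lambda,\mu}$. Moreover, $g\in I(v_{\lambda,\mu})$ if $\lambda>0$, and $g'\in I(v_{\lambda,\mu})$ if $\mu>0$.
\item $v_{\lambda,0}$ is invariant under the stabilizer in $S_6$ of the partition $12|34|56$.
\item $v_{0,\mu}$ is invariant under the stabilizer in $S_6$ of the pair $\{5,6\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call the six forms in the table $z_1,\dots,z_6$. The differences $gz_i-z_i$ and $g'z_i-z_i$ are, respectively,
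\[
-z_5,\ -z_4,\ -z_5,\ -2z_4,\ -2z_5,\ -2z_5
\qquad\text{and}\qquad
-z_3,\ 0,\ -2z_3,\ 0,\ -z_6,\ -2z_6 .
\]
Since $\mu<v(2)$, statement (1) follows from (M2).

By (M1), $v_{\lambda,0}$ is also obtained by giving weight $0$ to $x_1,x_3,x_5$ and weight $\lambda$ to $x_1-x_2$, $x_3-x_4$, $x_5-x_6$. This gives (2). When $\lambda=0$, the transposition $(56)$ preserves the valuation by (M2). So does $(23)$, which exchanges $z_3$ and $z_5$ and fixes the other $z_i$. Together with $g$ and $g'$, these generate the stabilizer of $\{5,6\}$. This gives (3).
\end{proof}

\begin{lemma}[{\bf The commutator survives}]\label{lem:dihedral}
Let $L/K$ be as in Theorem~\ref{thm:sextic}, and let $(\lambda,\mu)\ne(0,0)$. For any extension of $v_{\lambda,\mu}$ to $EL$, the inertia group in $\Gal(EL/L)$ contains an element that acts on $E$ as $(12)(34)$.
\end{lemma}

\begin{proof}
The group $\langle g,g'\rangle$ is dihedral of order $8$, and $[g,g']=(12)(34)$. Let $D$ and $I$ be the decomposition and inertia groups in $\Gal(EL/K)$, and let $D_1$ be the preimage of $\langle g,g'\rangle$ in $D$. By (V3), a Sylow $2$-subgroup $T$ of $D_1$ maps onto $\langle g,g'\rangle$. It contains the normal $2$-subgroup $I\cap D_1$. By Lemma~\ref{lem:square}(1) and (V3), we can therefore lift $g$ and $g'$ to $T$ so that one of the lifts lies in $I$. The commutator of the lifts lies in $I$ and acts on $E$ as $(12)(34)$. It fixes $L$, because the image of $T$ in $\Gal(L/K)$ is a $2$-group and so is abelian.
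\end{proof}

\subsection{The octagon}

A \emph{flag} is a partition of $\{1,\dots,6\}$ into three pairs, one of which is marked. The square above belongs to the flag $12|34|\underline{56}$, and relabeling the roots gives a square of valuations for any other flag. The element in Lemma~\ref{lem:dihedral} is then the product of the transpositions of the two unmarked pairs. Consider the following eight flags, indexed by $i$ modulo $8$, and the corresponding involutions $s_i$.
\[
\begin{array}{c|c|c||c|c|c}
i&\text{flag}&s_i&i&\text{flag}&s_i\\ \hline
0&\underline{12}|34|56&(34)(56)&4&\underline{15}|36|24&(36)(24)\\
1&12|\underline{34}|56&(12)(56)&5&15|\underline{36}|24&(15)(24)\\
2&\underline{34}|15|26&(15)(26)&6&\underline{36}|12|45&(12)(45)\\
3&34|\underline{15}|26&(34)(26)&7&36|\underline{12}|45&(36)(45)
\end{array}
\]
Let $S=\{s_0,\dots,s_7\}$. Consecutive $s_i$ commute, so $N(S)$ contains the octagon $M$ with edges $\{s_i,s_{i+1}\}$.

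\begin{lemma}[{\bf The octagon is essential}]\label{lem:octagon}
The restriction $H^1(N(S))\to H^1(M)$ is nonzero.
\end{lemma}

\begin{proof}
One reads from the table that $\langle s_i,s_{i+3}\rangle$ has an orbit of size $3$, and that $\langle s_i,s_{i+4}\rangle$ has an orbit of size $5$. Neither is a $2$-group. So every simplex of $N(S)$ is contained in some $\{s_i,s_{i+1},s_{i+2}\}$. Send the $s_i$, in order, to the vertices of a regular octagon centered at $0\in\R^2$, and extend linearly over each simplex. This gives a map $N(S)\to\R^2-\{0\}$ whose restriction to $M$ has winding number one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sextic}]
Consecutive flags share, alternately, their partition and their marked pair. By Lemma~\ref{lem:square}(2) and (3), their squares of valuations agree along the side $\mu=0$ in the first case, and along the side $\lambda=0$ in the second. Gluing the eight squares along these sides gives a continuous family of valuations on $E$ parametrized by a disk. The boundary of the disk is the union of eight consecutive arcs, the $i$th being the set $\max\{\lambda,\mu\}=\epsilon$ in the $i$th square. Identify the disk with $B(M)$ so that the $i$th arc becomes $B_{s_i}(M)$.

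Regard $G:=\Gal(EL/L)$ as a subgroup of $S_n$. By Lemma~\ref{lem:dihedral} it contains $S$. If $\ed(EL/L)\le1$, then Lemma~\ref{lem:last}(1) gives a $G$-stable subfield $F\subset EL$, of transcendence degree at most $1$, on which $G$ acts faithfully. By Lemmas~\ref{lem:dihedral} and~\ref{lem:octagon}, the hypotheses of Proposition~\ref{prop:criterion} hold with $j=2$. So $\trdeg_kF\ge2$, a contradiction.
\end{proof}

\section{Other covers, and open problems}

By Lemma~\ref{lem:special}, our bounds pass to covers that specialize to the general polynomial. We give one example. Let $\Ac_g$ be the moduli space of principally polarized complex abelian varieties of dimension $g$, and let $\Ac_{g,2}\to\Ac_g$ be the cover given by a symplectic basis of the $2$-torsion.

\begin{corollary}[{\bf Finding the 2-torsion points}]
For all $g\ge2$ and $r\ge1$,
\[
\RD^{(r)}(\Ac_{g,2}\to\Ac_g)\ \ge\ \frac{2g-3}{2^{r+1}-2}-3 .
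\]
\end{corollary}

\begin{proof}
Let $U\subset\Ac_g$ be the open set where the automorphism group is $\{\pm1\}$. It is smooth, and the cover is \'etale and Galois over it. Take $n=2g+1$. The Jacobian of $y^2=P(z)$ defines a $K$-point of $U$, and the fiber over this point has splitting field $E$. Let $p$ be its image in the scheme $U$. Since the local ring at $p$ is regular, $\C(U)$ has a valuation over $\C$, centered at $p$, with residue field $\C(p)\subset K$. For any extension of this valuation, the residue field of $\C(\Ac_{g,2})$ splits the fiber over $p$.

Suppose that the cover has a formula of depth $r$ in $d$ variables. Then $\C(\Ac_{g,2})\subset\C(U)_\bd$, with $m=5$ and $\bd=(d,\dots,d)$. By Lemma~\ref{lem:special}, the fiber over $p$ splits over $\C(p)_\bd$. Hence $E\subset K_\bd$, and Theorem~\ref{thm:survive} gives $2g+1\le(2^r-1)(2d+6)+4$.
\end{proof}

Each step of our induction halves the degree, because the reservoir consists of pairs. For this reason the method says nothing about formulas of depth greater than $\log_2n$. Theorem~\ref{thm:main} does show that the conjecture $\RD(n)\to\infty$ would follow from a positive answer to the next problem. In fact one would get $\RD(n)\ge n^{\delta}/2-3$ for large $n$.

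\begin{problem}[{\bf Depth reduction}]
Is there $\delta>0$ such that, for all large $n$, the value $\RD(n)$ is attained by a formula of depth at most $(1-\delta)\log_2n$?
\end{problem}

Even at depth one, a factor of two separates Corollary~\ref{cor:radicals} from the known upper bounds.

\begin{problem}[{\bf Reduction by radicals}]
Does $\RD^{(1)}(n)/n$ tend to $1$? Is $\RD^{(1)}(6)=2$?
\end{problem}

\end{document}
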